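\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\T{{\mathcal T}}
\def\eps{{\varepsilon}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}

\begin{document}

\title{K-theory of group Banach algebras depends on the exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a finitely generated group for which the K-theory of the algebra of convolution operators on $\ell^p$ changes between any two exponents in $[2,\infty]$. For the involutive algebras, every comparison map has a cokernel of infinite rank, in both degrees. For the non-involutive algebras, the range of a central trace on K-theory determines $p$ up to duality. This gives a negative answer to a question of Liao and Yu, understood in terms of the canonical maps or of traces.
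\end{abstract}

\section{Introduction}

Let $G$ be a discrete group. The conjectures of Baum-Connes and of Bost predict the same K-theory for the reduced $C^*$ algebra $C^*_r(G)$ and for $\ell^1(G)$. These two algebras belong to a family indexed by $p\in[1,\infty]$. Write $B^p_r(G)$ for the completion of the group ring $\C G$ in the norm of left convolution on $\ell^p(G)$, and $B^{p,*}_r(G)$ for its completion in the norm
$$\|f\|_{p,*}=\max\{\|f\|_{B(\ell^p(G))},\|f^*\|_{B(\ell^p(G))}\}.$$
By duality it is enough to consider $p\geq2$. For $2\leq p<p'\leq\infty$, interpolation gives contractive inclusions
$$\ell^1(G)\longrightarrow B^{p',*}_r(G)\xrightarrow{\ i_{p',p}\ }B^{p,*}_r(G)\longrightarrow C^*_r(G).$$

Liao and Yu \cite{LY} proved that if $G$ has property RD and lies in Lafforgue's class $\mathcal C'$ \cite{Laf}, then every $i_{p',p}$ is an isomorphism in K-theory, and so is $B^{p,*}_r(G)\to B^p_r(G)$. They asked whether $K_*(B^{p,*}_r(G))$ and $K_*(B^p_r(G))$ are independent of $p$ for all groups \cite[Section 5, Problem 3]{LY}. Independence of $p$ has also been established for classes of crossed products \cite{Chung}, Roe algebras \cite{ZZ} and groupoid algebras \cite{AOP}. Twisted groupoid algebras are the subject of the recent preprint \cite{twisted}, whose text we have not seen.

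In the opposite direction, OpenAI has constructed counterexamples to both surjectivity \cite{OA1} and injectivity \cite{OA2} of the Baum-Connes map, and Yu \cite{Yu} has refined the first construction to obtain projections of prescribed trace. The class which dies in \cite{OA2} is detected by cohomology of degree two. By \cite{HS} it survives in the maximal $C^*$ algebra, hence in $\ell^1(G)$. Thus the extreme map $i_{\infty,2}$ is not always an isomorphism in K-theory. This argument does not compare any two finite exponents.

The purpose of this article is to show that independence fails for every pair of exponents, and for one and the same group.

\begin{thm}\label{main1}
There is a finitely generated group $G$ such that, for $j=0,1$ and all $2\leq p<p'\leq\infty$, the cokernel of
$$(i_{p',p})_*:K_j(B^{p',*}_r(G))\to K_j(B^{p,*}_r(G))$$
has infinite rank.
\end{thm}

By the semi-continuity theorem of \cite[Section 3]{LY}, each class in $K_j(B^{p,*}_r(G))$ comes from some $p'>p$. For our group, $p'$ can never be chosen independently of the class.

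The algebras $B^p_r(G)$ are not in general linked by canonical maps, so we compare them by means of traces. If $Z$ is a central subgroup of $G$, restriction of functions to $Z$ is a trace. It defines a homomorphism $\tr_Z$ from $K_0(B^p_r(G))$ to the space of functions on $Z$. Our group has a direct factor $\Z$, which allows us to define $\tr_Z$ on $K_1$ as well (Section~\ref{sec:traces}).

\begin{thm}\label{main2}
The group $G$ of Theorem~\ref{main1} has a central subgroup $Z$ of exponent two with the following property. For $j=0,1$ and all $2\leq p<p'\leq\infty$, there is $x\in K_j(B^{p,*}_r(G))$ such that
$$\tr_Z(x)\notin\operatorname{span}_\C\,\tr_Z\big(K_j(B^{p'}_r(G))\big).$$
Consequently, for $p,p'\in[1,\infty]$, an isomorphism $K_j(B^p_r(G))\cong K_j(B^{p'}_r(G))$ preserving $\tr_Z$ exists if and only if $p'=p$ or $1/p+1/p'=1$.
\end{thm}

The isomorphisms of \cite{LY} are obtained by passing through other completions of $\C G$, and all isomorphisms obtained in this way preserve $\tr_Z$. We do not claim that our K-theory groups are different as abstract groups.

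\begin{cor}\label{assembly}
For the same $G$, the map $K_j(\ell^1(G))\to K_j(B^p_r(G))$ is not surjective for any $p\in(1,\infty)$ and $j=0,1$. Hence no $L^p$ assembly map which factors through $K_j(\ell^1(G))$ is surjective.
\end{cor}

The proof has three parts. The first is the mechanism of \cite{OA1}, for which we rely on the account in \cite{Yu}. Linear codes placed on the expanders inside one of Osajda's groups \cite{Osajda} turn the expander projection of \cite{HLS} into a projection $P$ in a reduced group $C^*$ algebra. We prove the version that we need. The second part is a non-abelian analogue of these codes, which makes $P$ belong to $B^{p,*}_r(G)$ for $p$ as large as we wish. The third part is a central extension, by which convolution operators on finite abelian groups appear in the corner of $P$. The $L^p$ spectrum of a measure on an abelian group may grow with $p$, as is classical \cite{Zafran,Sarnak}. We arrange that a spectral gap closes near a prescribed exponent, and show that beyond this exponent no K-theory class has the trace of the corresponding projection.

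\section{Spectra and central traces}\label{sec:traces}

In this section, we collect two elementary facts about the algebras of a finitely generated group $G$. Their elements are regarded as functions on $G$. We write $\rho_p$ for the spectral radius in $B^{p,*}_r(G)$.

\begin{lem}\label{interp}
Let $2\leq p<p_1<\infty$, and define $\alpha\in(0,1]$ by $1/p=(1-\alpha)/p_1+\alpha/2$. For $y\in B^{p_1,*}_r(G)$,
\begin{equation}\label{radius}
\rho_p(y)\leq\rho_{p_1}(y)^{1-\alpha}\|y\|_{C^*_r(G)}^\alpha.
\end{equation}
Suppose that $y$ is self-adjoint, and that its spectrum in $C^*_r(G)$ lies in $[-\eps,\eps]\cup F$ with $F$ finite. Then its spectrum in $B^{p,*}_r(G)$ lies in $\{|z|\leq\rho_{p_1}(y)^{1-\alpha}\eps^\alpha\}\cup F$.
\end{lem}

{\bf Proof. }
For \eqref{radius}, apply the Riesz-Thorin theorem to the powers of $y$ and $y^*$. Let $\psi(z)=\prod_{c\in F}(z-c)$. By \eqref{radius} applied to $y^k\psi(y)$, every $z$ in the spectrum satisfies $|z|^k|\psi(z)|\leq C(\rho_{p_1}(y)^{1-\alpha}\eps^\alpha)^k$, with $C$ independent of $k$. Let $k\to\infty$.
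\qed
\medskip

Suppose now that $G=G_0\times\Z$ and that $Z\subset G_0$ is central. Let $B$ be $B^p_r(G)$ or $B^{p,*}_r(G)$. For a matrix $f$ over $B$, put $\tr_Z(f)=\sum_lf_{ll}|_Z$. Evaluation at a central element is a continuous trace on $B$, so $\tr_Z$ is defined on $K_0(B)$.

Let $\partial$ be the derivation $(\partial f)(g,k)=kf(g,k)$. Up to a scalar it generates an isometric action of the circle on $B$, so its domain is dense and closed under inversion. For an invertible matrix $v$ in this domain, put
$$\tr_Z[v]=\tr_Z(v^{-1}\partial v).$$
Along a line segment of such matrices, the derivative of the right side is $\tr_Z(\partial(v^{-1}\dot v))=0$. Homotopies can be taken polygonal, so $\tr_Z$ is defined on $K_1(B)$. If $e\in B$ is an idempotent supported on $G_0$ and $u$ is the generator of $\Z$, then
\begin{equation}\label{suspension}
\tr_Z[1-e+eu]=\tr_Z[e].
\end{equation}
In both degrees, $\tr_Z$ commutes with the canonical maps between our algebras.

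\begin{defi}
Let $\mathcal E^p$ be the vector space of functions $f|_Z$, where $f\in B^p_r(G)$ has the following property. For some $C,c>0$ and every $R\geq0$, there is $f_R\in\C G$ supported in the ball of radius $R$ with $\|f-f_R\|_{B^p_r(G)}\leq C\exp(-cR)$.
\end{defi}

\begin{lem}\label{approx}
For $j=0,1$ we have $\tr_Z(K_j(B^p_r(G)))\subset\mathcal E^p$.
\end{lem}

{\bf Proof. }
Every idempotent matrix is close to, hence equivalent to, an idempotent
$$\tfrac12+(f-\tfrac12)\big(1+4(f^2-f)\big)^{-1/2},$$
where $f$ is a matrix over $\C G$ and $\|f^2-f\|<1/4$. The binomial series converges geometrically, and its $k$-th term is supported in a ball of radius $O(k)$. Every class in $K_1$ is represented by a matrix $v$ over $\C G$. Choose a matrix $f$ over $\C G$ with $\|1-fv\|<1$, and argue in the same way with $v^{-1}\partial v=\sum_k(1-fv)^kf\,\partial v$.
\qed

\section{Expanders and small cancellation}

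In this section, we fix a group $\Gamma$ containing expanders, and study how they overlap. Lemmas~\ref{diagrams}--\ref{extension} are variants of the projection estimates of \cite{ACGH} and of the overlap and extension arguments of \cite{OA1,Yu}.

By Lubotzky, Phillips and Sarnak \cite{LPS}, for each large prime $\mathsf q\equiv1\pmod{404}$ the group $PSL_2(\F_{\mathsf q})$ has a connected Cayley graph of degree $102$ with the following properties. Its girth is at least $2\log_{101}\mathsf q$, its diameter is $O(\log\mathsf q)$, and its adjacency operator has norm at most $2\sqrt{101}$ on the orthogonal complement of the constants. The generators are indexed by a fixed set $\T$ of $102$ \emph{types}, with a fixed-point-free involution $t\mapsto t^{-1}$. Exactly one edge of each type leaves each vertex.

Put $\lambda=1/1000$. By Dirichlet's theorem, we can choose a sequence $X_n$ of these graphs, with $N_n$ vertices and girth $g_n$, such that
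$$N_n<N_{n+1},\qquad 2^{n+2}\mid N_n,\qquad 1<\lfloor\lambda g_n\rfloor<\lfloor\lambda g_{n+1}\rfloor.$$
The degrees and the ratios of diameter to girth are bounded, so Osajda's theorem \cite{Osajda} applies. It provides a labelling of the directed edges of $\bigsqcup X_n$ by a finite set with a fixed-point-free involution, with three properties. Opposite edges have inverse labels. Edges leaving the same vertex have distinct labels. The label of a reduced path of length at least $\lambda g_n$ in $X_n$ is not the label of any other path in $\bigsqcup X_m$.

Choose integers $3\leq\kappa_n\leq n+2$ taking every value $\kappa\geq3$ infinitely often, and put $\eta_n=2^{-\kappa_n}$. Fix types $t_1,t_2$ with $t_2\neq t_1^{\pm1}$. In $X_n$, \emph{mark} exactly $\eta_nN_n$ edges of type $t_2$, together with their opposites. Refine the labels so that a label $s$ also records the type $t(s)$ and whether the edge is marked. The three properties persist. Let $S$ be the resulting finite set of labels, and regard it as a set of non-zero elements of a large prime field $\F$. The directed edges of $X_n$ are identified with $X_n\times\T$, so the labelling is a word $w_n\in\F^{X_n\times\T}$.

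\begin{lem}\label{codes}
If $\F$ is large enough, then for all large $n$ there is a linear subspace $D_n\subset\F^{X_n\times\T}$ such that
\begin{itemize}
\item[(i)] $w_n\in D_n$ and $\dim D_n\leq N_n^{1/10}+1$;
\item[(ii)] a non-zero word of $D_n$ has at most $N_n/1000$ zeros;
\item[(iii)] $D_n$ restricts onto $\F^{O\times\T}$ for every ball $O\subset X_n$ of radius $11\lambda g_n$.
\end{itemize}
\end{lem}

{\bf Proof. }
Write $N=N_n$. Let $D_n$ be spanned by $w_n$ and $k=\lfloor N^{1/10}\rfloor$ independent uniform words. Non-zero multiples of $w_n$ have no zeros. A linear combination involving one of the random words is uniform, so it has more than $N/1000$ zeros with probability at most $2^{102N}|\F|^{-N/1000}$. This is at most $2^{-N}$ if $\F$ is large, and there are $2^{o(N)}$ combinations.

Since $N\geq101^{g_n/2-1}$, we have $|O\times\T|\leq CN^{23\lambda}\leq N^{1/20}$ for large $n$. So (iii) fails with probability at most $N|\F|^{N^{1/20}-k}$, which tends to zero.
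\qed
\medskip

Fix $\F$ and the $D_n$, and discard the finitely many other graphs. Let $\Gamma$ be the group generated by $S$, in which $s^{-1}$ is the inverse of $s$ and the labels of closed paths of the $X_n$ are the relators. Let $Y$ be its Cayley graph, with metric $d$. A \emph{copy} is a label-preserving map $X_n\to Y$. The group $\Gamma$ acts simply transitively on the copies of $X_n$. We identify a copy with its image $A$, and write $g_A,D_A,w_A$ for $g_n,D_n,w_n$. We use the following standard facts.

\begin{itemize}
\item[(S1)] Copies are isometrically embedded and convex \cite[Lemma 2.15]{GS}.
\item[(S2)] A reduced path lying in two distinct copies $A,B$ has length less than $\lambda\min(g_A,g_B)$. This is immediate from the labelling.
\item[(S3)] Every simple closed path of $Y$ bounds a disc diagram in which the boundary of each face is a simple closed path of a copy, and faces sharing an edge belong to distinct copies (\cite[Lemma 2.13]{Gruber}, \cite[Section 2]{GS}).
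\item[(S4)] In a disc diagram with at least two faces, call \emph{arcs} the maximal paths whose inner vertices have degree two. Give a face with $k$ exterior and $l$ interior arcs the \emph{curvature} $6-2k-l$. By Euler's formula the total curvature is at least $6$ (Strebel's formula, see \cite[Section 2]{GS}).
\end{itemize}

In a diagram as in (S3), an interior arc of a face $\Pi$ has length less than $\lambda|\partial\Pi|$, and a geodesic arc has length at most $|\partial\Pi|/2$. Also $l\geq k$. Therefore:
\begin{itemize}
\item[(S5)] A face of positive curvature has at most three interior arcs and exactly one exterior arc, which is not geodesic. Its curvature is at most $3$, with equality only if it has one interior arc.
\end{itemize}

\begin{lem}\label{diagrams}
(i) A closed path of length $R$ in $Y$ is, as a chain modulo $2$, a sum of closed paths lying in copies, of total length at most $2R$.

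(ii) Let $u,u'$ be vertices of a copy $A$, joined by a path $\gamma$ which consists of at most three geodesics and has no inner vertex in $A$. Then $d(u,u')\leq4\lambda g_A$.
\end{lem}

{\bf Proof. }
(i) We use induction on $R$. We may assume that the path is simple and that its diagram has at least two faces. Take a face $\Pi$ of positive curvature, and replace its exterior arc by the rest of $\partial\Pi$. By (S5) the length drops by at least $(1-6\lambda)|\partial\Pi|\geq|\partial\Pi|/2$.

(ii) After deleting loops, we may assume that $\gamma$ is simple, of length at least two, with $u\neq u'$. Close it up by a simple path in $A$ and take a diagram as in (S3). Among the simple paths $\sigma$ from $u$ to $u'$ in the diagram which map into $A$, choose one for which the subdisc $\Delta$ bounded by $\gamma$ and $\sigma$ is minimal. No face of $\Delta$ with an edge on $\sigma$ belongs to $A$, since otherwise $\sigma$ could be rerouted around that face. So (S2) applies to the arcs of faces along $\sigma$.

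Attach to $\Delta$ one more face, bounded by $\sigma$ and a new edge. If $\sigma$ consists of $l$ arcs, the new face has curvature $4-l$. The old faces satisfy (S5). One of positive curvature therefore has a corner of $\gamma$ in the interior of its exterior arc, and there are at most two corners. By (S4), $6\leq(4-l)+6$. Thus $l\leq4$, and $\sigma$ has length at most $4\lambda g_A$.
\qed
\medskip

Fix a base vertex $o\in Y$. In each copy $A$ choose a vertex $o_A$ nearest to $o$, and put
$$A^\circ=\{v\in A:d(v,o_A)>10\lambda g_A\}.$$
Write $A\prec B$ if $A\neq B$ and $B$ meets $A^\circ$.

\begin{lem}\label{far}
(i) If $A\prec B$, then every geodesic from $o$ to a vertex of $B$ has a subpath in $A$ of length greater than $\lambda g_A$. In particular $d(o,A)<d(o,B)$, and the sets $A^\circ$ are pairwise disjoint.

(ii) There is a spanning tree of $Y$ such that every edge outside it lies in some copy $A$ and has both endpoints in $A^\circ$.
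\end{lem}

{\bf Proof. }
(i) Let $v\in A^\circ\cap B$, and let $\gamma$ be a geodesic from $o$ to $y\in B$. Let $v'$ be the first vertex of $A$ on a geodesic from $y$ to $v$. By (S1) and (S2), $d(v,v')<\lambda g_A$, so $d(o_A,v')>9\lambda g_A$. If $\gamma$ missed $A$, the path through $o_A,o,y,v'$ would contradict Lemma~\ref{diagrams}(ii). So $\gamma$ meets $A$, by convexity in a subpath, say from $u$ to $u'$. The same lemma, for the paths through $o_A,o,u$ and through $u',y,v'$, bounds $d(o_A,u)$ and $d(u',v')$ by $4\lambda g_A$. Hence $d(u,u')>\lambda g_A$.

(ii) Take a spanning tree whose paths from $o$ are geodesics. An edge $a$ outside it determines a simple closed path. This path consists of two geodesics, directed away from $o$, from a vertex $o'$ to a point $c$ which is an endpoint or the midpoint of $a$. Take a diagram as in (S3). If it has more than one face, then (S4) and (S5) force exactly two faces of positive curvature, each with one interior arc. One of these has $c$, but not $o'$, in the interior of its exterior arc. So, whether or not there is more than one face, some copy $A$ contains both $a$ and a terminal segment of one of the two geodesics of length at least $(1-\lambda)g_A/2$. Then
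$$d(o_A,c)\geq d(o,c)-d(o,A)\geq(1-\lambda)g_A/2>10\lambda g_A+1,$$
as required.
\qed
\medskip

We shall consider functions on three sets of \emph{sites}: the set $\Gamma\times\T$, the set $\Gamma\times S$ of directed edges of $Y$, and the set of undirected edges of $Y$. A site $(v,t)\in\Gamma\times\T$ has the single vertex $v$, and belongs to a copy $A$ if $v$ does. A site of $A$ is \emph{far in $A$} if all its vertices lie in $A^\circ$, and \emph{near in $A$} otherwise. A site is \emph{free} if it is far in no copy. The near sites of $A$ lie in the ball of radius $11\lambda g_A$ about $o_A$, which spans a tree in $A$.

\begin{lem}\label{extension}
Fix one of the three sets of sites and an abelian group of values. For every copy $A$, let $\mathcal C_A$ be a set of functions on the sites of $A$, such that every function on the near sites extends to a member of $\mathcal C_A$. Then every function on the free sites extends to a function $x$ on all sites with $x|_A\in\mathcal C_A$ for all $A$. Moreover:
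\begin{itemize}
\item[(i)] if $0\in\mathcal C_A$ for all $A$, we can require $x|_A=0$ whenever $x$ vanishes on the near sites of $A$;
\item[(ii)] for any one copy $A$, every member of $\mathcal C_A$ is the restriction of a function $x$ with $x|_B\in\mathcal C_B$ for all $B$.
\end{itemize}
\end{lem}

{\bf Proof. }
A site is far in at most one copy. A near site of $B$ is either free, or far in some $A\prec B$. By Lemma~\ref{far}(i) we can therefore define $x$ on the far sites of $B$ by induction on $d(o,B)$, choosing any extension at each step. This also gives (i). For (ii), take $o\in A$. Then all near sites of $A$ are free.
\qed

\section{Construction of the group}

In this section, we attach three groups $V,W,Z$ to $\Gamma$ and define $G$.

Let $\mathcal D$ be the compact group of all $x\in\F^{\Gamma\times\T}$ such that $x|_A\in D_A$ for every copy $A$, and let $V$ be its Pontryagin dual. By Lemmas~\ref{codes}(iii) and \ref{extension}(ii), each restriction map $\mathcal D\to D_A$ is onto. The group $\Gamma$ acts on $V$, and finitely many orbits generate $V$. This is the analogue of the abelian group in \cite{OA1,Yu}.

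Let $H=\bigoplus_\Z\F$. Take a group $H_a\cong H$ for each directed edge $a$ of $Y$, and write $h_a$ for the element corresponding to $h\in H$. Let $W$ be the free product of the $H_a$ modulo the following relations, for every copy $A$: the groups $H_a$ with $a$ in $A$ commute, and
\begin{equation}\label{relations}
\prod_{a\text{ in }A}(y(a)h)_a=1\qquad(y\in D_A^\perp,\ h\in H).
\end{equation}
The group $\Gamma$ acts on $W$ by translating edges, and $\Z$ acts by shifting $H$. Finitely many orbits of $\Gamma\times\Z$ generate $W$.

\begin{lem}\label{free}
For each type $t$, the free product of the groups $H_{(1,s)}$ with $t(s)=t$ embeds in $W$.
\end{lem}

{\bf Proof. }
Take $o=1$, so that the edges $(1,s)$ are free. For each $s$ of type $t$, apply Lemma~\ref{extension}(i) with $\mathcal C_A=D_A$ to the function equal to $1$ at $(1,s)$ and to $0$ on all other free directed edges. Call the extension $x_s$. We claim that on any copy $B$, at most one $x_s$ is non-zero.

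If $x_s|_B\neq0$, then $x_s$ is non-zero on a near edge of $B$. That edge is either $(1,s)$, or far in a copy preceding $B$. So there is a chain $A_1\prec\dots\prec A_k=B$ with $(1,s)$ in $A_1$. Suppose that $s'\neq s$ gives a second chain, starting at $A_1'$. A copy has only one edge of type $t$ leaving $1$, so $A_1\neq A_1'$. If $1\in B$, then both chains consist of $B$ alone, which is impossible. So $1\notin B$, and both chains have at least two terms. Let $\gamma$ be a geodesic from $1$ to $B$. Applying Lemma~\ref{far}(i) repeatedly to initial segments of $\gamma$, we find a subpath in $A_1$ of length greater than $\lambda g_{A_1}$. As $A_1$ is convex and contains $1$, we may take this subpath to start at $1$. The same holds for $A_1'$, contrary to (S2). This proves the claim.

In particular, at most one $x_s$ is non-zero at any edge $a$. Send $h_a$ to $x_s(a)h$ in the factor $H_{(1,s)}$ of the free product if $x_s(a)\neq0$, and to the identity if there is no such $s$. By the claim, all the relations of $W$ are respected. We obtain a left inverse to the natural map from the free product to $W$.
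\qed
\medskip

We turn to the center. For $0<\eta<1$, let $\omega(\eta)\in(0,1/2)$ be the number whose binary entropy is $\eta/2$. Then $\omega(\eta)=\eta^{1+o(1)}$ as $\eta\to0$, and a set of size $N$ has at most $2^{\eta N/2}$ subsets of size at most $\omega(\eta)N$.

Write $N=N_n$, $\eta=\eta_n$ and $m=\lfloor N^{1/3}\rfloor$. Put
$$Z_n=(\F_2^m\otimes\F_2^m)\oplus\F_2^{\eta N}.$$
Its characters are indexed by pairs $(\Theta,y)$, where $\Theta$ is a bilinear form on $\F_2^m$ and $y\in\F_2^{\eta N}$.

\begin{lem}\label{twist}
If $N$ is large enough in terms of $\eta$, there are elements $z_v=(b_v\otimes b_v',b_v'')\in Z_n$, indexed by $v\in X_n$, such that
\begin{itemize}
\item[(i)] any $\lfloor N^{1/4}\rfloor$ of the $b_v$ are linearly independent, and likewise for the $b_v'$;
\item[(ii)] any $\lfloor\omega(\eta)N\rfloor$ of the $b_v''$ are linearly independent;
\item[(iii)] the Fourier transform of $\mu_n=N^{-1}\sum_v\delta_{z_v}$ satisfies
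$$|\widehat\mu_n(\Theta,0)-2^{-\rk\Theta}|\leq N^{-1/10},\qquad|\widehat\mu_n(\Theta,y)|\leq2\sqrt\eta\quad(y\neq0);$$
\item[(iv)] the $z_v$ generate $Z_n$.
\end{itemize}
\end{lem}

{\bf Proof. }
Choose all the vectors independently and uniformly. Then (i) fails with probability at most $2(N+1)^{N^{1/4}}2^{-m}$, and (ii) with probability at most $2^{-\eta N/2}$. The expected value of the character $(\Theta,y)$ at $z_v$ is $2^{-\rk\Theta}$ if $y=0$, and $0$ otherwise. By Hoeffding's inequality, (iii) fails with probability at most
$$2^{m^2+1}\exp(-N^{4/5}/2)+2^{m^2+\eta N+1}\exp(-2\eta N).$$
All three bounds tend to zero. Since $\eta\leq1/8$, (iii) shows that $\widehat\mu_n<1$ at non-trivial characters, which gives (iv).
\qed
\medskip

Fix such elements. For each value of $\kappa_n$ there are finitely many $n$ to which the lemma does not apply, and for these we take $Z_n=0$ instead. Let $Z=\bigoplus_nZ_n$.

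Define a $Z$-valued cochain $\zeta_n$ on the undirected edges of $X_n$: the edge of type $t_1$ leaving $v$ has value $z_v$, and all other edges have value $0$. On a tree every cochain is a coboundary. So Lemma~\ref{extension} gives a cochain $\zeta$ on $Y$ which is cohomologous to $\zeta_n$ on every copy of $X_n$, for every $n$. By Lemma~\ref{diagrams}(i), its sum $\zeta(\gamma)$ over a closed path $\gamma$ is invariant under translation. It thus defines a conjugation-invariant homomorphism to $Z$ on the kernel of the map from the free group onto $\Gamma$. Pushing out, we obtain a central extension
$$1\to Z\to\widetilde\Gamma\to\Gamma\to1$$
in which the label of a closed path $\gamma$ equals $\zeta(\gamma)$.

The graph $X_n$ stays connected when the edges of type $t_1^{\pm1}$ are removed, because $2\sqrt{101}+2<100$. So each $z_v$ is the value of a closed path, and $S$ generates $\widetilde\Gamma$.

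\begin{defi}
Let $G_0=(V\times W)\rtimes(\widetilde\Gamma\times\Z)$, where $\widetilde\Gamma$ acts through $\Gamma$, and $\Z$ acts trivially on $V$ and by the shift on $W$. Let $G=G_0\times\Z$.
\end{defi}

The subgroup $Z$ is central in $G$. The group $G$ is generated by $S$ and finitely many elements of the kernel of the retraction $G\to\widetilde\Gamma$. We use the corresponding word length.

\begin{lem}\label{length}
An element of $Z_n$ of length at most $R$ in $G$ is a sum of at most $2R$ of the elements $z_v$, $v\in X_n$.
\end{lem}

{\bf Proof. }
Applying the retraction, we see that the element equals $\zeta(\gamma)$ for a closed path of length at most $R$. Use Lemma~\ref{diagrams}(i), and project from $Z$ to $Z_n$.
\qed

\section{Projections in $B^{p,*}_r(G)$}

In this section, we construct the expander projection and show that it is available at every finite exponent.

Fix an integer $\nu\geq1$ and a subspace $H^{(\nu)}\subset H$ of dimension $\nu$. For a directed edge $a=(g,s)$, let $e_a\in\C W$ be the average over the image of $H_a^{(\nu)}$. Let $f_a\in\C V$ be the projection whose Fourier transform is the indicator function of $\{x\in\mathcal D:x(g,t(s))=s\}$. Fourier expansion on $\F$ shows that $\|f_a\|_{\ell^1}\leq1$. Put $c_a=f_ae_a$. For $S'\subset S$ put
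$$U(S')=\sum_{s\in S'}c_{(1,s)}\,s\,c_{(1,s^{-1})}\in\C G_0.$$
We shall use the self-adjoint element
$$T=\tfrac1{100}\,U(\{s:t(s)\neq t_1^{\pm1}\})$$
and the elements $U_1=U(\{s:t(s)=t_1\})$ and $U_2=U(\{s:t(s)=t_2,\ s\text{ marked}\})$.

There are many labels of each type, so the $\ell^1$ norm of $T$ is of no use. The role of $W$ is to provide the following estimate.

\begin{lem}\label{norm}
Let $2\leq p<\infty$ and $\eps>0$. If $\nu$ is large enough, then $\|T\|_{p,*}\leq1+\eps$.
\end{lem}

{\bf Proof. }
Let $q$ be the dual number of $p$, and let $L=|\F|^\nu$. Fix a type $t$. Consider the bipartite graph which joins each $g\in G$ to the cosets $H^{(\nu)}_{(1,s)}g$ with $t(s)=t$. By Lemma~\ref{free}, it is a forest and each coset has $L$ elements. Root each component at an element of $G$. For $\xi\in\ell^p(G)$, the quantity $(\sum_{t(s)=t}\|e_{(1,s)}\xi\|_p^p)^{1/p}$ is the $\ell^p$ norm of the function
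$$C\mapsto L^{-1/q}\sum_{g\in C}\xi(g)$$
on the set of cosets. Split this sum into the children and the parent of $C$. An element $g$ is a child of at most one coset, so by H\"older's inequality the children contribute at most $\|\xi\|_p$. It is the parent of at most $|S|$ cosets. Hence
$$\Big(\sum_{t(s)=t}\|e_{(1,s)}\xi\|_p^p\Big)^{1/p}\leq(1+|S|L^{-1/q})\|\xi\|_p,$$
and the same holds with $p$ and $q$ exchanged. For $S'=\{s:t(s)=t\}$ we obtain
\begin{align*}
|\langle U(S')\xi,\xi'\rangle|&\leq\sum_{s\in S'}\|e_{(1,s^{-1})}\xi\|_p\|e_{(1,s)}\xi'\|_q\\
&\leq(1+|S|L^{-1/q})(1+|S|L^{-1/p})\|\xi\|_p\|\xi'\|_q.
\end{align*}
Finally, $T=T^*$ is an average of $100$ such elements.
\qed

\begin{prop}\label{gap}
The spectrum of $T$ in $C^*_r(G)$ lies in $[-1/2,1/2]\cup\{1\}$. Let $P$ be the spectral projection at $1$. There are mutually orthogonal projections $P_n\in\C G_0$ such that, in the strong topology,
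$$P=\sum_nP_n,\qquad PU_1P=\sum_n\mu_nP_n,\qquad PU_2P=\sum_n\eta_nP_n.$$
Moreover, $\tr_Z(\varphi P_n)=\tau_n\varphi$ for all $\varphi\in\C Z$, with a constant $\tau_n\geq|D_n|^{-\nu-1}$.
\end{prop}

{\bf Proof. }
We may work in the subgroup $G_1=(V\times W)\rtimes\widetilde\Gamma$. Lift $g\in\Gamma$ to $\tilde g\in\widetilde\Gamma$ by multiplying the label of any path $\gamma$ from $1$ to $g$ by $\zeta(\gamma)$. Decompose
$$\ell^2(G_1)=\bigoplus_{g\in\Gamma}\tilde g^{-1}\ell^2(V\times W\times Z).$$
The $(g,h)$ entry of $f\in\C G_1$ is then the restriction of $\tilde gf\tilde h^{-1}$ to $V\times W\times Z$. Thus $U(S')$ has the entry $c_ac_{\bar a}\delta_{\zeta(a)}$ at $(g,gs)$ for $s\in S'$, where $a=(g,s)$ and $\bar a$ is the opposite edge, and it has no other entries.

The Fourier transform in $V$ turns these matrices into fields over $x\in\mathcal D$ of operators on $\ell^2(\Gamma;\ell^2(W\times Z))$. Fix $x$. Call an edge $a$ \emph{active} if $\widehat f_a(x)=\widehat f_{\bar a}(x)=1$. The entries of $100T$ are contractions, supported on active edges. At most one active edge of each type leaves a vertex. Call a copy $A$ \emph{complete} if $x|_A=w_A$. All edges of a complete copy are active, so it is a connected component of the active graph. In particular, distinct complete copies are disjoint.

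Call a subgraph of $X_n$ \emph{sparse} if it has at most $N_n/1000$ directed edges. It then has at most $N_n/1000$ non-isolated vertices. Compressing the adjacency operator of $X_n$ to these vertices, we see that the adjacency operator of a sparse subgraph has norm at most
\begin{equation}\label{sparse}
2\sqrt{101}+102/1000<21.
\end{equation}

\emph{Outside the complete copies.} If $A$ is not complete, then $x|_A-w_A$ is a non-zero word of $D_A$. By Lemma~\ref{codes}(ii), the active edges of $A$ form a sparse subgraph. Now divide the active edges outside the complete copies into two sets, using Lemma~\ref{far}(ii). Those in the spanning tree form a forest of degree at most $102$, whose adjacency operator has norm at most $2\sqrt{101}$. The others form sparse subgraphs on the pairwise disjoint sets $A^\circ$. Hence $T$ has norm at most $42/100$ outside the complete copies.

\emph{On a complete copy $A$ of $X_n$.} After conjugation by a diagonal matrix with entries in $Z$, we can replace $\zeta$ by $\zeta_n$. The images of the groups $H_a^{(\nu)}$, for $a$ in $A$, generate a finite abelian group $C_A\subset W$. Decompose $\ell^2(W)$ according to its characters. By \eqref{relations}, a character is given by $\nu$ words of $D_A$, so $|C_A|\leq|D_n|^\nu$. It takes the value $1$ on $e_a$ if all these words vanish at $a$, and the value $0$ otherwise. For a non-trivial character only a sparse subgraph survives, and $T$ has norm at most $21/100$ by \eqref{sparse}.

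For the trivial character, $100T$ is the adjacency operator of $X_n$ without the edges of type $t_1^{\pm1}$. So $T$ fixes the constant functions, and has norm at most $(2\sqrt{101}+2)/100<1/2$ on their complement. The compressions of $U_1$ and $U_2$ to the constant functions are $\mu_n$ and $\eta_n$.

This proves the assertion on the spectrum. It also proves the three formulas, where $P_n$ is the part of $P$ carried by the complete copies of $X_n$.

It remains to identify $P_n$. Fix a copy $A$ of $X_n$, and put $E_A=\prod_{a\text{ in }A}c_a$. This is the indicator function of the event that $A$ is complete, multiplied by the average over $C_A$. Choose lifts $\hat v\in\widetilde\Gamma$ of the vertices of $A$ such that $\hat us\hat v^{-1}=\zeta_n(a)$ for each edge $a=(u,s)$ of $A$ from $u$ to $v$. They exist, and are unique up to a common factor in $Z$. Then
$$P_n=\frac1{N_n}\sum_{u,v\in A}\hat u^{-1}E_A\hat v.$$
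Indeed, the right side is unchanged if $A$ is translated. Its $(g,h)$ entry has one term for each copy $A'$ of $X_n$ containing $g$ and $h$, and after the diagonal conjugation for $A'$ this term is $E_{A'}/N_n$.

Only the terms with $u=v$ contribute to $\tr_Z(\varphi P_n)$. Since $\mathcal D\to D_A$ is onto, we obtain $\tau_n=E_A(1)=|D_n|^{-1}|C_A|^{-1}$.
\qed

\begin{cor}\label{available}
Let $2<p_1<\infty$. If $\nu$ is large enough, then $B^{p_1,*}_r(G)$ contains
$$M=\sum_n\mu_nP_n\qquad\text{and}\qquad Q_\kappa=\sum_{\kappa_n=\kappa}P_n\quad(\kappa\geq3).$$
\end{cor}

{\bf Proof. }
Take $p_1<p_2<p_3<\infty$. By Lemma~\ref{norm}, $\|T\|_{p_3,*}\leq1+\eps$ for large $\nu$. If $\eps$ is small, Lemma~\ref{interp} shows that $1$ is isolated in the spectrum of $T$ in $B^{p_2,*}_r(G)$. By holomorphic functional calculus, this algebra contains $P$, hence also $M=PU_1P$ and $PU_2P$. The spectrum of $PU_2P$ in $C^*_r(G)$ accumulates only at $0$. By Lemma~\ref{interp} again, each $2^{-\kappa}$ is isolated in its spectrum in $B^{p_1,*}_r(G)$. The corresponding idempotent is $Q_\kappa$.
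\qed

\section{Dependence of K-theory on $p$}

In this section, we prove the results stated in the introduction. Fix $2\leq p<p'<\infty$.

We choose the parameters in the following order. Take $\sigma\in(p,p')$. Take $p_1>p$ so large that the number $\alpha$ of Lemma~\ref{interp} satisfies $\alpha/2>1/\sigma$; this is possible because $\alpha/2\geq1/p-1/p_1$. Take $\nu$ as in Corollary~\ref{available}, and put $C=\max(1,\rho_{p_1}(M))$. For an integer $\kappa$, put
$$\eta=2^{-\kappa},\qquad\eps=2\sqrt\eta,\qquad r=\lfloor\kappa/\sigma\rfloor,\qquad\theta=2^{-r}.$$
Then $\eta^{1/\sigma}\leq\theta\leq2\eta^{1/\sigma}$. Since $\alpha/2>1/\sigma$ and $p'/\sigma>1$, we can fix $\kappa\geq3$ so large that
\begin{equation}\label{parameters}
C\eps^\alpha\leq\theta/2,\qquad6(2\theta)^{p'}\leq\omega(\eta).
\end{equation}
In particular $\eps\leq\theta/2$ and $\theta<1$. From now on we consider only those $n$ with $\kappa_n=\kappa$ to which Lemma~\ref{twist} applies. Let $\varphi_n\in\C Z_n$ be the projection whose Fourier transform is the indicator function of
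$$\{(\Theta,0):\rk\Theta\leq r\}.$$

The first inequality in \eqref{parameters} produces a projection at the exponent $p$.

\begin{prop}\label{exists}
For large $n_0$, the projection $e=\sum_{n\geq n_0,\ \kappa_n=\kappa}\varphi_nP_n$ belongs to $B^{p,*}_r(G)$.
\end{prop}

{\bf Proof. }
Choose $k\geq1$ such that
\begin{equation}\label{degree}
(2C)^{\kappa+2}(\theta/2)^k<(\theta/4)^{\kappa+1}(3\theta/4)^k,
\end{equation}
and put $\psi(z)=z^k\prod_{l=0}^\kappa(z-2^{-l})$. On the circle $|z|=3\theta/4$, the modulus of $\psi$ is at least the right side of \eqref{degree}. On the set $\Sigma=[-\eps,\eps]\cup\{2^{-l}:l\geq0\}$, it is at most $2^{\kappa+1}\eps^k$.

Let $Q$ be the sum of the $P_n$ with $n\geq n_0$ and $\kappa_n=\kappa$. It differs from $Q_\kappa$ by an element of $\C G$, so it is an idempotent of $B^{p_1,*}_r(G)$, and it commutes with $M$. Put $M'=QM$. Then $\rho_{p_1}(M')\leq C$ whatever the value of $n_0$, and therefore
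$$\rho_{p_1}(\psi(M'))\leq C^k(2C)^{\kappa+1}.$$
The element $M'$ is self-adjoint. By Lemma~\ref{twist}(iii), its spectrum in $C^*_r(G)$ lies within distance $N_{n_0}^{-1/10}$ of $\Sigma$. So for large $n_0$,
$$\|\psi(M')\|_{C^*_r(G)}\leq2^{\kappa+2}\eps^k.$$
By \eqref{radius} and \eqref{parameters}, $\rho_p(\psi(M'))$ is at most the left side of \eqref{degree}. Hence the spectrum of $M'$ in $B^{p,*}_r(G)$ misses the circle $|z|=3\theta/4$. Once $N_{n_0}^{-1/10}<\theta/4$, the spectral idempotent for the exterior of this circle is $e$, again by Lemma~\ref{twist}(iii).
\qed
\medskip

The second inequality in \eqref{parameters} produces an obstruction at the exponent $p'$. For $I\subset X_n$, write $z_I=\sum_{v\in I}z_v$.

\begin{prop}\label{functional}
For large $n$ with $\kappa_n=\kappa$, there is a linear functional $\Lambda_n$ of norm at most $3$ on $B^{p'}_r(Z_n)$ such that
$$|\Lambda_n(\varphi_n)|\geq1/2,\qquad\Lambda_n(\delta_{z_J})=0\quad\text{whenever }|J|\leq N_n^{1/4}.$$
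\end{prop}

{\bf Proof. }
Write $N=N_n$. We construct two functionals of norm at most one which nearly agree on short sums, but not on $\varphi_n$.

Let $\Theta=\sum_{l=1}^ry_l\otimes y_l'$, where the $y_l,y_l'$ are independent uniform linear forms on $\F_2^m$. Put $\Lambda'(\varphi)=\mathbb E\,\widehat\varphi(\Theta,0)$. This is an average of characters, so it has norm at most one, and $\Lambda'(\varphi_n)=1$. If $|J|\leq N^{1/4}$, then by Lemma~\ref{twist}(i) the bits $y_l(b_v),y_l'(b_v')$ with $v\in J$ are independent and uniform. Therefore
\begin{equation}\label{first}
\Lambda'(\delta_{z_J})=\prod_{v\in J}\prod_{l=1}^r\mathbb E\,(-1)^{y_l(b_v)y_l'(b_v')}=\theta^{|J|}.
\end{equation}

The second functional is a matrix coefficient on $\ell^{p'}(Z_n)$. Let $q'$ be the dual number of $p'$. By continuity there is $\beta\in(0,1/2)$, independent of $n$, with
$$\beta^{1/p'}(1-\beta)^{1/q'}+\beta^{1/q'}(1-\beta)^{1/p'}=\theta.$$
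The first term is at least $\beta^{1/p'}/2$, so $6\beta\leq\omega(\eta)$ by \eqref{parameters}. Let $\pi(I)=\beta^{|I|}(1-\beta)^{N-|I|}$ be the Bernoulli measure on subsets of $X_n$. Expanding a product over the vertices gives, for every $J$,
\begin{equation}\label{product}
\sum_I\pi(I)^{1/p'}\pi(I\triangle J)^{1/q'}=\theta^{|J|}.
\end{equation}
By Lemma~\ref{twist}(ii), the elements $z_I$ with $|I|\leq3\beta N$ are distinct. So the vectors
$$\xi=\sum_{|I|\leq2\beta N}\pi(I)^{1/p'}\delta_{z_I},\qquad\xi'=\sum_{|I|\leq3\beta N}\pi(I)^{1/q'}\delta_{z_I}$$
lie in the unit balls of $\ell^{p'}(Z_n)$ and $\ell^{q'}(Z_n)$ respectively. Put $\Lambda''(\varphi)=\langle\varphi*\xi,\xi'\rangle$.

If $|J|\leq N^{1/4}\leq\beta N$, then $\Lambda''(\delta_{z_J})$ is the part of the sum \eqref{product} with $|I|\leq2\beta N$. By the inequalities of H\"older and Hoeffding,
\begin{equation}\label{second}
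|\Lambda''(\delta_{z_J})-\theta^{|J|}|\leq\pi\{|I|>2\beta N\}^{1/p'}\leq\exp(-2\beta^2N/p').
\end{equation}
On the other hand, Fourier inversion gives $\|\varphi_n\|_\infty\leq2^{m^2}/|Z_n|=2^{-\eta N}$. The supports of $\xi$ and $\xi'$ have at most $2^{\eta N/2}$ elements each. Hence
$$|\Lambda''(\varphi_n)|\leq2^{-\eta N}\|\xi\|_1\|\xi'\|_1\leq2^{-\eta N}(2^{\eta N/2})^{1/q'+1/p'}=2^{-\eta N/2}.$$

Define $\Lambda_n(\delta_z)=0$ if $z=z_J$ for some $|J|\leq N^{1/4}$, and $\Lambda_n(\delta_z)=(\Lambda'-\Lambda'')(\delta_z)$ otherwise. By \eqref{first} and \eqref{second}, for large $n$ and all $\varphi$,
$$|(\Lambda_n-\Lambda'+\Lambda'')(\varphi)|\leq(N+1)^{N^{1/4}}\exp(-2\beta^2N/p')\|\varphi\|_\infty\leq\tfrac14\|\varphi\|_\infty.$$
The supremum norm is bounded by the convolution norm, so $\Lambda_n$ has the required properties.
\qed

\begin{prop}\label{obstruction}
The function $\tr_Z(e)$ does not belong to $\mathcal E^{p'}$.
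\end{prop}

{\bf Proof. }
By Proposition~\ref{gap}, $\tr_Z(e)=\sum\tau_n\varphi_n$, the sum being over $n\geq n_0$ with $\kappa_n=\kappa$. For such $n$, this function agrees with $\tau_n\varphi_n$ on $Z_n\setminus\{0\}$. Since $\Lambda_n(\delta_0)=0$, Proposition~\ref{functional} and Lemma~\ref{codes}(i) give, for infinitely many $n$,
\begin{equation}\label{lower}
|\Lambda_n(\tr_Z(e)|_{Z_n})|\geq\tau_n/2\geq\tfrac12|\F|^{-(\nu+1)(N_n^{1/10}+1)}.
\end{equation}

Suppose that $\tr_Z(e)=f|_Z$, with $f$ and $f_R$ as in the definition of $\mathcal E^{p'}$. Take $R=N_n^{1/4}/2$. By Lemma~\ref{length}, $\Lambda_n(f_R|_{Z_n})=0$. Restriction from $B^{p'}_r(G)$ to $B^{p'}_r(Z_n)$ is contractive, being the compression to $\ell^{p'}(Z_n)$. So the left side of \eqref{lower} is at most
$$3\|f-f_R\|_{B^{p'}_r(G)}\leq C'\exp(-cN_n^{1/4}),$$
with $C',c>0$ independent of $n$. This is a contradiction for large $n$.
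\qed
\medskip

{\bf Proof of Theorem~\ref{main2}. }
Let $p'<\infty$. Take $x=[e]$ if $j=0$, and $x=[1-e+eu]$ if $j=1$. By \eqref{suspension} and Proposition~\ref{obstruction}, $\tr_Z(x)\notin\mathcal E^{p'}$. The first assertion now follows from Lemma~\ref{approx}. The case $p'=\infty$ follows from the finite case, since $B^\infty_r(G)=\ell^1(G)$ maps to every $B^{p'}_r(G)$.

The image of $x$ in $K_j(B^p_r(G))$ has the same trace as $x$. So the ranges of $\tr_Z$ on $K_j(B^p_r(G))$, for $p\in[2,\infty]$, are pairwise distinct. If $q$ is dual to $p$, then $g\mapsto g^{-1}$ extends to a linear isometric anti-isomorphism $B^p_r(G)\to B^q_r(G)$ which fixes $Z$ pointwise. The induced isomorphism preserves $\tr_Z$ on $K_0$, and its negative preserves $\tr_Z$ on $K_1$. This gives the second assertion.
\qed
\medskip

{\bf Proof of Theorem~\ref{main1}. }
Choose exponents $p<s_1<s_2<\dots<p'$. As above, there are classes $x_k\in K_j(B^{s_k,*}_r(G))$ with $\tr_Z(x_k)\notin\mathcal E^{s_{k+1}}$. Suppose that a non-trivial integer combination of their images in $K_j(B^{p,*}_r(G))$ comes from $K_j(B^{p',*}_r(G))$. Let $k$ be the least index with a non-zero coefficient. All other classes in this relation come from $B^{s_{k+1},*}_r(G)$, so by Lemma~\ref{approx} their traces lie in the vector space $\mathcal E^{s_{k+1}}$. Then so does $\tr_Z(x_k)$, which is false. Hence the $x_k$ are linearly independent in the cokernel.
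\qed
\medskip

{\bf Proof of Corollary~\ref{assembly}. }
For $p\geq2$, apply Theorem~\ref{main2} with $p'=\infty$. For $p<2$, use the anti-isomorphism above, which preserves $\ell^1(G)$.
\qed

\section{Open problems}

We close with some questions which our method does not settle.

\begin{enumerate}
\item Can $K_*(B^p_r(G))$ and $K_*(B^{p'}_r(G))$ be non-isomorphic as abstract groups, for $2\leq p<p'<\infty$? Can the canonical scalar trace distinguish them?
\item Can $(i_{p',p})_*$ fail to be injective for all $2\leq p<p'\leq\infty$?
\item Liao and Yu also ask whether $B^{p,*}_r(G)\to B^p_r(G)$ is always an isomorphism in K-theory. Our obstruction treats the two algebras alike, and we do not know the answer for the group constructed here.
\item Does Theorem~\ref{main1} hold for some torsion-free group, or for some exact group?
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{ACGH}
G.~N. Arzhantseva, C.~H. Cashen, D.~Gruber, and D.~Hume.
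\newblock Negative curvature in graphical small cancellation groups.
\newblock arXiv:1602.03767.

\bibitem{AOP}
A.~Austad, E.~Ortega, and M.~Palmstr{\o}m.
\newblock Polynomial growth and property $RD_p$ for \'etale groupoids with applications to K-theory.
\newblock arXiv:2304.14458.

\bibitem{twisted}
\newblock Canonical K-theory comparisons for twisted $L^p$ groupoid algebras.
\newblock Preprint, arXiv:2612.30796, 2026.

\bibitem{Chung}
Y.~C. Chung.
\newblock Dynamical complexity and K-theory of $L^p$ operator crossed products.
\newblock arXiv:1611.09000.

\bibitem{Gruber}
D.~Gruber.
\newblock Groups with graphical $C(6)$ and $C(7)$ small cancellation presentations.
\newblock {\em Trans. Amer. Math. Soc.}, 367:2051--2078, 2015.

\bibitem{GS}
D.~Gruber and A.~Sisto.
\newblock Infinitely presented graphical small cancellation groups are acylindrically hyperbolic.
\newblock {\em Ann. Inst. Fourier}, 68:2501--2552, 2018. arXiv:1408.4488.

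\bibitem{HS}
B.~Hanke and T.~Schick.
\newblock The strong Novikov conjecture for low degree cohomology.
\newblock {\em Geom. Dedicata}, 135:119--127, 2008.

\bibitem{HLS}
N.~Higson, V.~Lafforgue, and G.~Skandalis.
\newblock Counterexamples to the Baum-Connes conjecture.
\newblock {\em Geom. Funct. Anal.}, 12:330--354, 2002.

\bibitem{Laf}
V.~Lafforgue.
\newblock K-th\'eorie bivariante pour les alg\`ebres de Banach et conjecture de Baum-Connes.
\newblock {\em Invent. Math.}, 149:1--95, 2002.

\bibitem{LY}
B.~Liao and G.~Yu.
\newblock K-theory of group Banach algebras and Banach property RD.
\newblock arXiv:1708.01982, 2017.

\bibitem{LPS}
A.~Lubotzky, R.~Phillips, and P.~Sarnak.
\newblock Ramanujan graphs.
\newblock {\em Combinatorica}, 8:261--277, 1988.

\bibitem{OA1}
OpenAI.
\newblock An irrational-trace counterexample to reduced Baum-Connes.
\newblock Preprint, github.com/openai/math, September 2026.

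\bibitem{OA2}
OpenAI.
\newblock A torsion-free counterexample to reduced Baum-Connes injectivity.
\newblock Preprint, github.com/openai/math, September 2026.

\bibitem{Osajda}
D.~Osajda.
\newblock Small cancellation labellings of some infinite graphs and applications.
\newblock {\em Acta Math.}, 225:159--191, 2020.

\bibitem{Sarnak}
P.~Sarnak.
\newblock Spectra of singular measures as multipliers on $L^p$.
\newblock {\em J. Funct. Anal.}, 37:302--317, 1980.

\bibitem{Yu}
G.~Yu.
\newblock Projections in reduced group $C^*$-algebras with prescribed trace values in $(0,1)$.
\newblock arXiv:2610.35674, 2026.

\bibitem{Zafran}
M.~Zafran.
\newblock On the spectra of multipliers.
\newblock {\em Pacific J. Math.}, 47:609--626, 1973.

\bibitem{ZZ}
J.~Zhang and D.~Zhou.
\newblock $L^p$ coarse Baum-Connes conjecture and K-theory for $L^p$ Roe algebras.
\newblock arXiv:1909.08712.

\end{thebibliography}

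\end{document}
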